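\documentclass[twocolumn,amssymb,aps,nofootinbib]{revtex4}
\usepackage{times,mathptmx,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\vb}{\mathsf{b}}
\newcommand{\vw}{\mathsf{w}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sym}{\mathrm{sym}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Random Kasteleyn cokernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the typical Kasteleyn cokernel of the classical planar matching
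problems when the edges have independent random multiplicities. For hexagons,
Aztec diamonds, and a large class of Jacobi-Trudi graphs, the cokernel follows
the Cohen-Lenstra distribution at all primes simultaneously, apart from
finitely many at which it cannot. For example, if each edge is doubled with a
fixed probability, then the odd part of the cokernel is cyclic with limiting
probability $0.9775\ldots$, and the enumeration is not round.

By a second method, which treats finitely many primes at a time, we obtain the
same distribution for domino tilings of a rectangle. We also prove that the
tree group of a randomly weighted planar grid has the same limiting
distribution as that of a dense random graph.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

The number of perfect matchings of a planar bipartite graph is the absolute
determinant of its Kasteleyn-Percus matrix $M$. Kuperberg \cite{Kuperberg}
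proposed studying the abelian group $\coker M$, which refines this number. He
proved that it is $\Z/2\oplus\Z/4\oplus\dots\oplus\Z/2^n$ for the Aztec diamond
of order $n$, and he conjectured similarly rigid answers for plane partitions
and Jacobi-Trudi matrices. These enumerations are \emph{round}: they have only
small prime factors. To know what is special about their cokernels, one should
know what a Kasteleyn cokernel ordinarily looks like.

In this article we answer that question for the same graphs with random edge
multiplicities. The answer does not depend on the lattice or on the strength of
the disorder. It is the distribution that Cohen and Lenstra \cite{CL}
conjectured for class groups of imaginary quadratic fields. In
Section~\ref{s:tilings} we prove this for hexagons, Aztec diamonds, and
Jacobi-Trudi graphs (Theorem~\ref{th:main}). The result is uniform enough in
the prime to give the probability that the cokernel is cyclic, once finitely
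many bad primes are discarded. In Section~\ref{s:grids} we treat domino tilings
of rectangles (Theorem~\ref{th:rect}) and the tree groups, or sandpile groups,
of planar grids (Theorem~\ref{th:tree}).

Friedman and Washington \cite{FW} found the Cohen-Lenstra distribution in
cokernels of Haar-random matrices. Following work of Maples \cite{Maples}, Wood
\cite{Wood:integral} proved that it is universal for matrices with independent
entries, and Nguyen and Wood \cite{NW} extended this to all primes at once.
Wood \cite{Wood:sandpile} also showed that tree groups of dense random graphs
follow the symmetric analogue of this distribution \cite{CKLPW}, and
M\'esz\'aros \cite{Meszaros:regular} treated random regular graphs. More recent
work allows prescribed patterns of zeroes
\cite{Meszaros:band,KLY,Rajagopal}. For instance, a Haar-random band matrix
must have at least logarithmic width \cite{Meszaros:band}. In all results of
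this kind that we know, either a typical row has unboundedly many random
entries, or the pattern of non-zero entries is itself random and has no
geometry. Our matrices have at most five non-zero entries in each row, in
positions dictated by a planar lattice.

The proof of Theorem~\ref{th:main} sweeps across the graph by zigzag paths. It
shows that no solution of $Mf=0$, modulo any good prime, is sparse near the end
of the sweep. Then the last few zigzags act like uniformly random equations.
We borrow the exposure of one equation at a time from Maples and the ``watch
list'' of large primes from Nguyen and Wood. A rectangle has no long boundary
zigzag, so there we use transfer matrices. We obtain a spectral gap by methods
from quantum spin chains \cite{FNW,AAV}, as Brand\~ao, Harrow, and Horodecki
\cite{BHH} did for random circuits. The gap alone only handles long rectangles,
and the main step is an induction on scales that removes this restriction. Its
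conclusion resembles the logarithmic-depth anticoncentration of circuits with
Haar-random gates \cite{DHB}.

\section{Preliminaries}
\label{s:prelim}

\subsection{Graph conventions}

Edges have integer weights. An edge of positive weight can be read as that many
parallel edges, and an edge of weight $0$ as a missing edge. If $G$ is planar
and bipartite, we fix a Kasteleyn-flat signing of it, and $M$ is the signed,
weighted adjacency matrix, with black rows and white columns. For non-negative
weights, $|\det M|$ is the weighted number of perfect matchings
\cite{Kuperberg}.

We regard white vertices as unknowns and black vertices as equations. The
solutions of $Mf=0$ with values in an abelian group $A$ form the group
$$\Hom(\coker M^T,A)\cong\Hom(\coker M,A).$$
If $A=\Z/m$, this group is isomorphic to $\coker M\otimes\Z/m$. Likewise if $G$
is connected and has tree group $J$, then the harmonic $A$-valued functions on
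$G$ form the group $A\oplus\Hom(J,A)$.

Let $\mu$ be a probability distribution on a finite set of at least two
positive integers. A prime $p$ is \emph{good} if it divides none of these
values and they are not all congruent mod $p$. A positive integer is good if
its prime factors are. Only finitely many primes are bad. If the values are $1$
and $2$, the only bad prime is $2$.

Bad primes must be excluded when the weights are independent with law $\mu$. If
$p$ divides a value, then typically a positive fraction of the rows of $M$
vanish mod $p$. If all values are congruent mod $p$, then the rank of $M$ mod
$p$ is not random.

\subsection{Random abelian groups}
\label{s:groups}

The \emph{Cohen-Lenstra group} $\Gamma=\prod_p\Gamma_p$ has independent
factors, with
$$\P(\Gamma_p\cong H)=\frac1{|\Aut H|}\prod_{k\ge1}(1-p^{-k})$$
for each finite abelian $p$-group $H$. The cokernel of a uniformly random
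$D\times D$ matrix over $\Z/m$ converges in distribution to
$\Gamma\otimes\Z/m$ as $D\to\infty$ \cite{FW}. The group $\Gamma_p$ is cyclic
with probability
$$\gamma_p=\Bigl(1+\frac1{p^2-p}\Bigr)\prod_{k\ge2}(1-p^{-k})=1-O(p^{-4}).$$

The symmetric analogue $\Gamma^\sym$ also has independent factors, with
$$\P(\Gamma^\sym_p\cong H)=\frac{\sigma(H)}{|H|\,|\Aut H|}
\prod_{k\ge0}(1-p^{-2k-1}).$$
Here $\sigma(H)$ is the number of perfect symmetric pairings
$H\times H\to\mathbb{C}^*$. For every finite abelian group $A$, the expected
number of surjections onto $A$ is $1$ for $\Gamma$ and $|{\wedge^2A}|$ for
$\Gamma^\sym$ \cite{Wood:integral,Wood:sandpile}.

Wood's moment theorem \cite[Thm.~3.1]{Wood:integral} gives a converse. Let
$X_n$ be random finitely generated abelian groups. Suppose that
$\E|\Sur(X_n,A)|$ converges to $1$ (respectively to $|{\wedge^2A}|$) for every
finite $A$ with $mA=0$. Then $X_n\otimes\Z/m$ converges in distribution to
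$\Gamma\otimes\Z/m$ (respectively to $\Gamma^\sym\otimes\Z/m$).

\section{Lozenge and domino tilings}
\label{s:tilings}

\subsection{Hexagons and Aztec diamonds}

The Aztec diamond graph $Z_A(n)$ has white vertices $\vw(i,j)$ with
$0\le i\le n$ and $1\le j\le n$, and black vertices $\vb(i,j)$ with
$1\le i\le n$ and $1\le j\le n+1$. The neighbors of $\vb(i,j)$ are those of
$$\vw(i,j-1),\quad\vw(i,j),\quad\vw(i-1,j-1),\quad\vw(i-1,j)$$
that exist.

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$ be a partition and let
$\ell=\lambda_1+n$. We call the numbers $\lambda_i+n+1-i$ \emph{dents} and the
other elements of $[1,\ell]$ \emph{gaps}. The graph $Z(\lambda,n)$ has a white
vertex $\vw(0,j)$ for each dent $j$. For $1\le i\le n$ it has white vertices
$\vw(i,j)$ with $1\le j\le\ell-i$ and black vertices $\vb(i,j)$ with
$1\le j\le\ell-i+1$. The neighbors of $\vb(i,j)$ are those of
$$\vw(i,j-1),\quad\vw(i,j),\quad\vw(i-1,j)$$
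that exist. Its matchings are the lozenge tilings of a dented trapezoid, or the
semistandard tableaux of shape $\lambda$ with entries at most $n$.

Up to forced edges, $Z(\lambda,n)$ is the graph that Kuperberg attaches to a
Jacobi-Trudi matrix. If $\lambda=(c^a)$ and $n=a+b$, it is likewise the hexagon
graph $Z(a,b,c)$ of plane partitions in a box. The forced edges are removed by
pivots at pendant vertices, which do not change the cokernel at good primes.

For $0<\delta<1$, we say that $\lambda$ is \emph{$\delta$-spread} if
$\lambda_1\le n/\delta$ and
$$\lambda_i-\lambda_j\ge\delta n\quad\text{whenever}\quad
j-i\ge(1-\delta)n.$$
Hexagons whose sides have bounded ratios are $\delta$-spread for a fixed
$\delta$.

In the rest of this section $c$ and $C$ are positive constants that depend only
on $\mu$ and $\delta$ and may change from line to line.

\begin{theorem}
Let $G$ be $Z_A(n)$, or $Z(\lambda,n)$ with $\lambda$ $\delta$-spread. Give its
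edges independent weights with law $\mu$.

(a) For every good $m\le\exp(n^{1/5})$, the total variation distance between
the distributions of $\coker M\otimes\Z/m$ and $\Gamma\otimes\Z/m$ is at most
$C\exp(-cn^{1/5})$.

(b) With probability at least $1-C\exp(-cn^{1/6})$, the $p$-part of $\coker M$
is cyclic for every good prime $p>\exp(n^{1/6})$.
\label{th:main}
\end{theorem}

\begin{corollary}
As $n\to\infty$, the part of $\coker M$ at the good primes is cyclic with
probability tending to $\prod_{p\text{ good}}\gamma_p$. For each fixed $r>0$,
the number of matchings has a prime factor greater than $n^r$ with probability
tending to $1$.
\end{corollary}

\begin{proof}
Part (a) gives the joint distribution at the good primes below any constant
$y$. By (a) and a union bound, the probability that some good $p$-part with
$y\le p\le\exp(n^{1/6})$ is not cyclic is $O(y^{-3})+o(1)$. Part (b) covers the
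remaining primes. Now let $y\to\infty$.

For the second claim, let $X$ count the prime factors of $\det M$ between $n^r$
and $\exp(n^{1/6})$. We apply (a) to these primes and their pairwise products.
The errors sum to $o(1)$, so $\E X=\sum1/p+O(1)\to\infty$ and the variance of
$X$ is at most $\E X+o(1)$. Thus $\P(X=0)\to0$.
\end{proof}

For example, double each edge independently with a fixed probability strictly
between $0$ and $1$. Then the odd part of the cokernel is cyclic with limiting
probability $\prod_{p>2}\gamma_p=0.9775\ldots$.

\subsection{Sweeping by zigzags}

We assume from now on that $n$ is large. Let $\epsilon$ be the smallest atom of
$\mu$. In $\Q$, or in $\F_p$ with $p$ good, a weight takes any given value with
probability at most $1-\epsilon$. By Hadamard's inequality every minor of $M$
is at most $\exp(Cn^2)$ in absolute value. Consequently:
\begin{description}
\item[(H)] Each submatrix of $M$ has the same rank over $\F_p$ as over $\Q$,
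except for at most $Cn^2$ primes $p$.
\end{description}

Let $W_k$ and $B_k$ be the sets of white and black vertices with first
coordinate $k$. In both graphs $B_k\cup W_k$ is a zigzag path with black ends.
The other edges at $B_k$ go to $W_{k-1}$, and we call them \emph{side edges}.
Every vertex of $W_{k-1}$ has at least one, and every vertex of $B_k$ has at
most two.

Let $R$ be $\Q$, or $\Z/m$ with $m$ good, so that the weights are units in $R$.
Given $f:W_{k-1}\to R$, let $g_j$ be the contribution of the side edges to the
equation $\vb(k,j)$. We eliminate the unknowns along the path. The result is
that the equations $B_k$ can be solved on $W_k$ if and only if
\begin{equation}
\rho_k(f)=g_1+u_2g_2+u_2u_3g_3+\cdots
\label{e:rho}
\end{equation}
vanishes, where
$$u_j=-\frac{M_{\vb(k,j-1),\vw(k,j-1)}}{M_{\vb(k,j),\vw(k,j-1)}}.$$
The solution is then unique. For fixed $f$, all of the $u_j$ and $g_j$ are
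independent.

Let $U_k(R)$ be the module of solutions of $B_1,\dots,B_k$ on
$W_0\cup\dots\cup W_k$. Then $U_0(R)=R^n$, and $U_k(R)$ is isomorphic to the
kernel of $\rho_k$ on $U_{k-1}(R)$. An element of $U_k(R)$ is also determined
by its values on $W_k$. Indeed, in $Z(\lambda,n)$ the equation $\vb(i,j)$
determines the unknown $\vw(i-1,j)$, while in $Z_A(n)$ the set
$B_i\cup W_{i-1}$ is another path. By the \emph{past} at step $k$ we mean the
weights of the edges at $B_1,\dots,B_{k-1}$.

The first lemma is a version of Odlyzko's bound \cite{Odlyzko}.

\begin{lemma}
Let $p$ be good. Given the past, $\rho_k$ vanishes on $U=U_{k-1}(\F_p)$ with
probability at most $(1-\epsilon)^{\dim U}$.
\label{l:odlyzko}
\end{lemma}

\begin{proof}
Condition also on the $u_j$. The coefficients of $\rho_k$, as a linear form on
$\F_p^{W_{k-1}}$, are then independent, and each takes a given value with
probability at most $1-\epsilon$. The space $U$ embeds in $\F_p^{W_{k-1}}$. On
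its annihilator some $\dim U$ of the coefficients are determined by the others.
\end{proof}

\subsection{Solutions are not sparse}

Let $s=n^{9/10}$. Let $E_k$ be the event that for every good prime $p$, every
non-zero element of $U_k(\F_p)$ has more than $s$ non-zero values on $W_k$.
This event is determined by the past at step $k+1$.

\begin{lemma}
If $k\ge(1-\delta/2)n$, then $\P(E_k)\ge1-e^{-cn}$.
\label{l:dense}
\end{lemma}

\begin{proof}
There are $e^{o(n)}$ non-empty sets $S\subseteq W_k$ with $|S|\le s$. So it
suffices to fix $S$ and bound by $e^{-cn}$ the probability that, for some good
$p$, an element of $U_k(\F_p)$ has support exactly $S$ in $W_k$.

Let $\vw(k,j_0)$ be the last vertex of $S$. Let $F$ be $\Q$, or $\F_p$ with $p$
good. We extend each $x\in F^S$ by zero to $W_k$, and we call $x$
\emph{leading} if it is non-zero at $\vw(k,j_0)$. By solving the equations
backwards we will find a sequence of $N\ge\delta n/4$ linear tests that $x$
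must pass in order to extend to an element of $U_k(F)$. They have this
property:
\begin{description}
\item[($*$)] The weights can be revealed in stages so that the first $t$ stages
determine the first $t$ tests. Given the first $t-1$ stages, a leading $x$ that
has passed the first $t-1$ tests fails the next with probability at least
$\epsilon$.
\end{description}

In $Z_A(n)$ we take $N=k$. Test $t$ is that the equations $B_{k+1-t}$ can be
solved on $W_{k-t}$. It has the form \eqref{e:rho}, with path edges and side
edges exchanged. The extension of a leading $x$ to $W_{k+1-t}$ is non-zero. So
the tested quantity is a non-constant affine function of some new weight, which
gives ($*$).

In $Z(\lambda,n)$ the equations $B_k,\dots,B_2$ extend $x$ uniquely to
$W_{k-1},\dots,W_1$ by a Pascal recurrence with unit coefficients. The tests
are the equations $\vb(1,j)$ for the gaps $j$ with $j_0<j\le j_0+k$, in
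increasing order. The test at $j$ only involves weights at vertices $\vb(i,j')$
with $j'\le j$. If $x$ is leading, then its last non-zero value on $W_i$ is at
$\vw(i,j_0+k-i)$. Choose $i$ so that $j_0+k-i=j-1$. The tested quantity is an
affine function of the weight of the edge from $\vb(i,j)$ to $\vw(i,j-1)$, and
its slope is a unit times the value at $\vw(i,j-1)$. This gives ($*$).

To count these tests, note that $j_0+k\le\ell$. If the interval $(j_0,j_0+k]$
had fewer than $\delta n/4$ gaps, it would have more than $(1-3\delta/4)n$
dents. Since $\lambda$ is $\delta$-spread, there would be at least $\delta n$
gaps between the first and last of these dents, a contradiction.

Call the field $F$ \emph{open} if some leading $x\in F^S$ has passed all tests
so far. The vectors that have passed form a space of dimension at most $s$.
While $F$ is open, each test lowers this dimension with conditional probability
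at least $\epsilon$. By the Chernoff bound, whatever has happened before, $F$
stays open through $\lfloor N/2\rfloor$ further tests with probability at most
$e^{-cn}$.

We apply this first to $\Q$ and the first half of the tests. A field is open
exactly when deleting the column $\vw(k,j_0)$ from a certain submatrix of $M$
does not lower its rank. By (H), once $\Q$ is closed, at most $Cn^2$ of the
fields $\F_p$ are open. We apply the bound to each of these and the second half
of the tests.
\end{proof}

\subsection{One zigzag}

The sum \eqref{e:rho} is the endpoint of a random walk by affine maps, like the
walk of Chung, Diaconis, and Graham \cite{CDG}. Its steps depend on $f$ in an
uncontrolled way. We therefore use a Nash inequality \cite{DSC} that is
invariant under dilation.

\begin{lemma}
Let $m>1$ be good and let $f:W_{k-1}\to\Z/m$ have more than $s$ non-zero
values. Then
$$\bigl|\E\,e^{2\pi i\rho_k(f)/m}\bigr|\le\sqrt m\,\exp(-cs/\log^2m).$$
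If $m$ is a prime greater than $y=\lfloor\exp(n^{1/6})\rfloor$, then
$$\P(\rho_k(f)=0)\le2/\sqrt y.$$
\label{l:zigzag}
\end{lemma}

\begin{proof}
Set $u_1=1$. We obtain $\rho_k(f)$ from $0$ by applying the independent maps
$z\mapsto u_j(z+g_j)$ in decreasing order of $j$. On $\ell^2(\Z/m)$, let
$\tau_g$ and $D_u$ be translation and dilation. The $j$th map acts on
distributions by the contraction $\cT_j=(\E D_{u_j})(\E\tau_{g_j})$. Call
$j\ge2$ \emph{active} if a side edge at $\vb(k,j)$ leads to a value $a\ne0$ of
$f$. At least $s/2-1$ indices are active.

Fix an active $j$ and a vector $\psi$, and let
$$\phi=(\E\tau_{g_j})\psi,\qquad\Delta=\|\psi\|^2-\|\cT_j\psi\|^2.$$
If $X$ and $X'$ are independent copies of a random unitary operator, then
$$\|\psi\|^2-\|\E X\psi\|^2=\tfrac12\E\|X\psi-X'\psi\|^2.$$
Let $h$ be $a$ times the greatest common divisor of the differences of values
of $\mu$. Then $h\ne0$, because $m$ is good. Let $w>w'$ be two values of $\mu$
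and let $u=w/w'$. We apply the identity to each factor of $\cT_j$. Since
translations commute, it gives
$$\|\tau_h\phi-\phi\|^2\le C\Delta,\qquad\|D_u\phi-\phi\|^2\le C\Delta.$$

Write an integer $t\ge0$ as $t_0+wt_1$ with $0\le t_0<w$. Then
$$\tau_{th}=\tau_h^{t_0}D_u\,\tau_{w't_1h}\,D_u^{-1},\qquad w't_1\le t/u.$$
By induction $\tau_{th}$ is a word of length at most $C\log(t+2)$ in $\tau_h$
and $D_u^{\pm1}$. Thus if $K\ge2$ and $A_K$ is the average of $\tau_{th}$ over
$0\le t<K$, then $\|\phi-A_K\phi\|^2\le C\Delta\log^2K$. It follows that
\begin{equation}
\|\cT_j\psi\|^2\le\|\phi\|^2\le2\|A_K\phi\|^2+C\Delta\log^2K.
\label{e:nash}
\end{equation}

The span of the characters of order exactly $m$ is invariant under every
$\cT_j$, and $A_m$ annihilates it. By \eqref{e:nash}, each active $\cT_j$ has
norm at most $\exp(-c/\log^2m)$ on this span. A point mass has norm $1$ and a
character has norm $\sqrt m$, so the first claim follows.

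If $m>y$ is prime and $\psi$ is a probability distribution, then
$\|A_y\phi\|^2\le1/y$. By \eqref{e:nash}, as long as the squared norm stays
above $4/y$, each active step multiplies it by at most $\exp(-c/\log^2y)$.
Since $s/\log^3y\to\infty$, the final squared norm is at most $4/y$. This
proves the second claim.
\end{proof}

\subsection{Small and large primes}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For (a), let $d=\lceil n^{1/5}\rceil$. The modulus $m$ has at most $2d$ prime
factors. By Lemma~\ref{l:odlyzko}, except with probability
$Cd(1-\epsilon)^d$, each of the first $n-d$ steps lowers the dimension of the
solution space modulo each of these primes. In this case the equations
$B_1,\dots,B_{n-d}$ are independent modulo each prime, so
$U_{n-d}(\Z/m)\cong(\Z/m)^d$.

Let $k>n-d$, let $U=U_{k-1}(\Z/m)$, and suppose that $E_{k-1}$ holds. A
non-zero $f\in U$ has a multiple of prime order $p$, which is $m/p$ times a
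non-zero element of $U_{k-1}(\F_p)$. So Lemma~\ref{l:zigzag} applies to $f$.
The characters of $\Hom(U,\Z/m)$ are given by evaluation at the elements of
$U$. Therefore, given the past, the total variation distance from $\rho_k|_U$
to a uniformly random linear form is at most
$$m^{d+1/2}\exp(-cs/\log^2m)\le\exp(-cn^{1/2}).$$

By Lemma~\ref{l:dense}, $U_n(\Z/m)$ is thus within $C\exp(-cn^{1/5})$ in total
variation of the kernel of a uniformly random $d\times d$ matrix over $\Z/m$.
The same holds for the kernel of a uniformly random $D\times D$ matrix, for
every $D>d$. Indeed its first $D-d$ rows are dependent mod $p$ with probability
at most $\sum_{j>d}p^{-j}$. We let $D\to\infty$ to obtain (a).

For (b), define the \emph{excess} of a good prime $p>y$ after step $k$ to be
$\dim U_k(\F_p)-(n-k)$. It rises by $1$ when $\rho_k$ vanishes on
$U_{k-1}(\F_p)$ and is otherwise unchanged. Its final value is the $p$-rank of
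$\coker M$. The weights are positive and $G$ has a matching, so $\det M\ne0$.
By (H), before each step at most $Cn^2$ primes have positive excess, and the
past determines which ones.

Let $p$ be such a prime before step $k$. If $k-1<(1-\delta/2)n$, then by
Lemma~\ref{l:odlyzko} its excess rises with probability at most
$(1-\epsilon)^{\delta n/2}$. Otherwise, if $E_{k-1}$ holds, we apply
Lemma~\ref{l:zigzag} to one non-zero element of $U_{k-1}(\F_p)$, and the
probability is at most $2/\sqrt y$. So the probability that any excess ever
reaches $2$ is at most $Cn^3(e^{-cn}+y^{-1/2})$.
\end{proof}

\section{Rectangles and tree groups}
\label{s:grids}

In this section we fix $m\ge2$ and $\epsilon>0$. Following Wood, we call a
random integer \emph{balanced} if, for each prime $p\mid m$, it lies in each
residue class mod $p$ with probability at most $1-\epsilon$. The weights are
independent, but they need not be identically distributed.

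\begin{theorem}
Let $G$ be the grid graph with $2L$ columns and $T$ rows. Suppose that the
vertical weights are prime to $m$ and the horizontal weights are balanced. If
$L\to\infty$ and $T/\log L\to\infty$, then $\coker M\otimes\Z/m$ converges in
distribution to $\Gamma\otimes\Z/m$.
\label{th:rect}
\end{theorem}

\begin{theorem}
Let $J$ be the tree group of the grid graph with $L$ columns and $T$ rows.
Suppose that all weights are positive, prime to $m$, and balanced. If
$L\to\infty$ and $T/\log L\to\infty$, then $J\otimes\Z/m$ converges in
distribution to $\Gamma^\sym\otimes\Z/m$.
\label{th:tree}
\end{theorem}

Both theorems apply to weights with law $\mu$ when $m$ is good. The hypothesis
of Theorem~\ref{th:tree} forces $m$ to be odd, but that of
Theorem~\ref{th:rect} does not. For example, forbid each horizontal domino on a
$2n\times2n$ board independently with a fixed probability strictly between $0$
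and $1$. Then the number of tilings is odd with limiting probability
$\prod_{k\ge1}(1-2^{-k})=0.2887\ldots$.

\subsection{Transfer matrices}

Fix a finite abelian group $A$ with $mA=0$. Constants now depend on $A$, $m$,
and $\epsilon$. A \emph{configuration} assigns a pair $(x_j,y_j)\in A^2$ to
each \emph{site} $j\in[1,L]$. We define two types of \emph{gates}, which are
linear maps of configurations with a parameter $\xi\in\Z/m$.
\begin{description}
\item[$\bullet$] In the \emph{dimer model}, a gate of type 1 adds $\xi x_j$ or
$\xi x_{j+1}$ to $y_j$. A gate of type 2 adds $\xi y_j$ to $x_j$ or to
$x_{j+1}$.
\item[$\bullet$] In the \emph{tree model}, a gate of type 1 adds
$\xi(x_j-x_{j+1})$ to $y_j$ and subtracts it from $y_{j+1}$. A gate of type 2
adds $\xi y_j$ to $x_j$.
\end{description}
Gates of the same type commute. A \emph{layer} is the product of one gate of a
given type in each possible position. A \emph{circuit} is a product of layers
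of alternating types, with independent, balanced parameters. Let $V$ be the
group of configurations with all $y_j=0$.

In Theorem~\ref{th:rect}, condition on the vertical weights. The vertical edges
form a forest. So we can rescale the rows and columns of $M$ by units mod $m$
until the equation at a black vertex $(j,t)$ reads
$$f(j,t+1)=f(j,t-1)+\xi f(j-1,t)+\xi'f(j+1,t),$$
with $f=0$ outside the grid. The coefficients are independent and balanced. Let
$(1,1)$ be white, and let $x_j$ and $y_j$ be the most recent values of $f$ in
columns $2j-1$ and $2j$. Then each row of equations is a layer of the dimer
model. If $g$ is the resulting circuit, there are $|gV\cap V'|$ solutions. Here
$V'$ is defined by the vanishing of all $y_j$ if $T$ is odd, and of all $x_j$
if $T$ is even.

In Theorem~\ref{th:tree}, let $x_j$ be the value of a function at the $j$th
vertex of a row. Let $y_j$ be its increment along the edge below, times the
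weight of that edge, with $y_j=0$ in the first row. Harmonicity in the row
determines the weighted increments above it by a layer of type 1. The next row
of values is then given by a layer of type 2, whose parameters are the inverses
of the vertical weights. So there are $|gV\cap V'|$ harmonic functions, where
$g$ has $2T-1$ layers and $V'=V$.

Gates act unitarily on the $\ell^2$ space of configurations. Let $P_i$ be the
expectation of the $i$th layer, and let $v$ and $v'$ be the indicator functions
of $V$ and $V'$. For a circuit with $t$ layers,
\begin{equation}
\E|gV\cap V'|=\langle v',P_t\cdots P_1v\rangle.
\label{e:moment}
\end{equation}

For an interval $I$ of sites, let $G_I$ be the group generated by the gates
that only involve sites in $I$. Let $\Pi_I$ be the orthogonal projection that
averages over $G_I$, with $\Pi_\emptyset=1$, and let $\Pi=\Pi_{[1,L]}$.

Consider the subsets $Y\subseteq A^2$ of the form $B\times B$ in the dimer
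model, or $(a+B)\times B$ in the tree model, where $B$ is a subgroup of $A$.
The \emph{span} of a configuration is the smallest such $Y$ that contains all
of its pairs. We prove the following lemma in Section~\ref{s:orbits}.

\begin{lemma}
For each $Y$ there is a finite abelian group $\Omega_Y$ and a map
$q:Y\to\Omega_Y$ whose image generates $\Omega_Y$, with $q(x,0)=0$ and with
this property. If $|I|$ is large, two configurations on $I$ are in the same
$G_I$-orbit if and only if they have the same span $Y$ and the same
\emph{charge} $\sum_jq(x_j,y_j)$. The order of $\Omega_Y$ is $1$ in the dimer
model and $|B|\,|{\wedge^2B}|$ in the tree model.
\label{l:orbits}
\end{lemma}

As $k\to\infty$, a sequence of $k$ independent uniform elements of $Y$ has span
$Y$ with probability $1-o(1)$, and its charge equidistributes in $\Omega_Y$.
Thus an orbit with span $Y$ has $(1+o(1))|Y|^{|I|}/|\Omega_Y|$ elements.
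Counting completions in the same way gives:
\begin{description}
\item[(E)] If we forget at least $k$ sites of a uniform element of an orbit
with span $Y$, then the remaining pairs are independent and uniform in $Y$, up
to an error $o(1)$ in total variation as $k\to\infty$.
\end{description}
The orbit with span $Y$ and charge $0$ meets each of $V$ and $V'$ in
$(1+o(1))|B|^L$ elements, and orbits with non-zero charge miss $V$. Summing
over orbits $O$, we obtain
\begin{equation}
\langle v',\Pi v\rangle=\sum_O\frac{|O\cap V|\,|O\cap V'|}{|O|}
\longrightarrow\sum_Y|\Omega_Y|
\label{e:limit}
\end{equation}
as $L\to\infty$. Likewise $\|\Pi v\|$ and $\|\Pi v'\|$ are bounded
independently of $L$. It remains to show that the quantities in
\eqref{e:moment} and \eqref{e:limit} differ by $o(1)$.

\subsection{A spectral gap}

\begin{lemma}
There is a constant $0<\theta<1$ with the following property. If $P$ and $P'$
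are the expectations of two layers of opposite types on any interval $I$, then
$$\|P'(1-\Pi_I)P\|\le\theta.$$
\label{l:gap}
\end{lemma}

\begin{proof}
First consider three consecutive blocks of sites, each of length at least $k$.
Let $\Pi_{12}$, $\Pi_{23}$, and $\Pi_{123}$ be the projections for their
unions. We claim that if $k$ is large, then
\begin{equation}
\|\Pi_{12}\Pi_{23}-\Pi_{123}\|\le1/3.
\label{e:blocks}
\end{equation}

Start from any configuration, with span $Y$, and regard the projections as
Markov operators. We use (E) at each step and ignore errors that are $o(1)$ as
$k\to\infty$. After we apply $\Pi_{12}$, block 2 has the span of blocks 1 and 2
together, so blocks 2 and 3 have span $Y$. After we apply $\Pi_{23}$, block 2
has span $Y$ and block 3 is independent and uniform in $Y$. After we apply
$\Pi_{12}$ again, blocks 1 and 2 are uniform among the configurations with span
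$Y$ whose charge complements that of block 3. By (E), the uniform distribution
on the whole orbit has the same description. So the symmetric matrix
$\Pi_{12}\Pi_{23}\Pi_{12}-\Pi_{123}$ has absolute row sums $o(1)$, and hence
norm $o(1)$. This norm is the square of the one in \eqref{e:blocks}, which
proves the claim. We fix such a $k$.

Suppose that $|I|\ge2k$, and divide $I$ into blocks with lengths in $[k,2k)$.
Let $\Pi_i$ be the projection for the union of blocks $i$ and $i+1$, or $1$ if
there is no block $i+1$. Let $h_i=1-\Pi_i$ and $H=\sum_ih_i$. Non-consecutive
$h_i$ commute. By \eqref{e:blocks}, the non-zero eigenvalues of $h_i+h_{i+1}$
are at least $2/3$, so
$$h_ih_{i+1}+h_{i+1}h_i\ge-(h_i+h_{i+1})/3.$$
Therefore $H^2\ge H/3$ and $H\ge(1-\Pi_I)/3$. This is the argument of Fannes,
Nachtergaele, and Werner \cite{FNW}.

Next we follow the proof of the detectability lemma \cite{AAV}. Suppose that
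$\Pi_I\psi=0$. Let $\phi_{-1}=\prod_{i\text{ even}}\Pi_i\psi$, let
$\phi_i=\Pi_i\phi_{i-2}$ for odd $i\ge1$, and let $\phi$ be the last of these
vectors. For odd $i$ we have $h_i\phi=0$. For even $i$ we have
$h_i\phi_{i-3}=0$, so
$$\|h_i\phi\|\le\|h_i\phi_{i+1}\|
\le\|\phi_{i+1}-\phi_{i-1}\|+\|\phi_{i-1}-\phi_{i-3}\|.$$
Summing the squares gives
$$\|\phi\|^2/3\le\langle\phi,H\phi\rangle\le4(\|\psi\|^2-\|\phi\|^2).$$
Thus $\|\phi\|^2\le\frac{12}{13}\|\psi\|^2$.

Let $N_1$ and $N_2$ be the abelian groups generated by the gates of each type
in $I$, and let $\pi_1$ and $\pi_2$ average over them. The vector $\phi$ is an
average of vectors $g\psi$. Each such $g$ is a product of boundedly many
elements of $N_1\cup N_2$, because the group of two blocks has bounded order
and words on disjoint intervals can be carried out in parallel. So some element
of $N_1\cup N_2$ moves $\psi$ by at least $c\|\psi\|$, and
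\begin{equation}
\|(1-\pi_1)\psi\|^2+\|(1-\pi_2)\psi\|^2\ge c\|\psi\|^2.
\label{e:poincare}
\end{equation}
If $|I|<2k$, the same reasoning applies with $\phi=\Pi_I\psi=0$.

Say that $P$ has type 1. If $\xi$ is balanced and $\zeta\ne1$ is an $m$th root
of unity, then $|\E\zeta^\xi|\le1-c$. Decomposing into characters of $N_1$, we
see that
$$\|P\psi\|^2\le\|\psi\|^2-c\|(1-\pi_1)\psi\|^2,$$
and similarly for $P'$ and $\pi_2$. Let $\|\psi\|=1$ and $\Pi_I\psi=0$. We have
$\|(1-\pi_1)P\psi\|\le\|(1-\pi_1)\psi\|$. So the two inequalities, together
with \eqref{e:poincare} for $P\psi$, give
$$\|P'P\psi\|^2\le1-c\|P\psi\|^2\le1-c\|P'P\psi\|^2.$$
Since $\Pi_I$ commutes with $P$, this proves the lemma.
\end{proof}

\subsection{Induction on scales}

Since $\|v\|^2=|A|^L$, Lemma~\ref{l:gap} proves the two theorems when
$T/L\to\infty$. To reach a square we must remove this exponential factor.

\begin{proposition}
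For every circuit with $t\ge C\log(2L)$ layers,
$$\|P_t\cdots P_1v\|^2\le CL.$$
The same holds with $v'$ in place of $v$.
\label{p:scales}
\end{proposition}

\begin{proof}
Let $F(t,L)$ be the supremum of the left side over all circuits with $t$ layers
on $L$ sites and over both initial vectors. It is non-increasing in $t$. Define
$\eta>0$ by $\theta=e^{-10\eta}$. Suppose that for some $s\ge0$, $\alpha\ge0$,
and $D\ge1$,
\begin{equation}
F(s,L)\le De^{\alpha L}\quad\text{for all }L.
\label{e:hyp}
\end{equation}
Let $\alpha'=\max(\alpha-\eta,0)$. We claim that there is a $D'$ such that for
all $t\ge1$ and all $L$,
\begin{equation}
F(s+t,L)\le D'e^{5\eta t}e^{\alpha'L}(1+D'e^{-5\eta t})^L.
\label{e:step}
\end{equation}

The claim implies the proposition. Indeed \eqref{e:hyp} holds with $s=0$ and
$\alpha=\log|A|$. While $\alpha>\eta$, we take $t$ to be a large constant and
obtain \eqref{e:hyp} with $\alpha-\eta/2$ and new values of $s$ and $D$. After
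finitely many steps $\alpha\le\eta$. Then we take
$t=\lceil\log(2L)/(5\eta)\rceil$.

To prove the claim, we scan the sites from left to right and record where
invariance fails. For $a\le b$, let
$$Q_{a,b}=\Pi_{[a,b-1]}-\Pi_{[a,b]}.$$
For fixed $a$, these operators and $\Pi_{[a,L]}$ are mutually orthogonal
projections with sum $1$. After each failure we skip $2t$ sites and start
again. This decomposes the identity into mutually orthogonal projections
$$Q=Q_{a_1,b_1}\cdots Q_{a_r,b_r}\Pi_{[a_{r+1},L]},$$
where $a_1=1$ and $a_{i+1}=b_i+2t+1$. At most $\binom Lr$ of them have $r$
failures. Fix one, and let $\psi=P_s\cdots P_1v$ and $P=P_{s+t}\cdots P_{s+1}$.
We will bound $\|QP\psi\|^2$.

For an interval $I$, let $I^j$ be $I$ enlarged by $j$ sites on each side,
within $[1,L]$. The \emph{cone} of $I$ consists of the gates of layer $s+j$
that lie in $I^{t-j+1}$, for $1\le j\le t$. Let $C_I$ be the expectation of
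their product. The cones of the intervals $[a_i,b_i]$ and $[a_{r+1},L]$ involve
disjoint sets of sites. A gate outside these cones commutes with all later
gates in the cones and with $Q$. So we may discard all such gates from $P$
without decreasing $\|QP\psi\|$.

We need two properties of cones. The first is that
\begin{equation}
\|(1-\Pi_I)C_I\|\le\theta^{\lfloor t/2\rfloor}.
\label{e:cone}
\end{equation}
If $I\subseteq I'$, then $1-\Pi_I=(1-\Pi_I)(1-\Pi_{I'})$, and $\Pi_{I'}$
commutes with the gates in $I'$. So by Lemma~\ref{l:gap} for $I^1$, the product
of $1-\Pi_I$ with the last two layers of the cone has norm at most $\theta$.
This product is unchanged if we multiply it on the right by $1-\Pi_{I^2}$. The
remaining layers form the cone of $I^2$, and \eqref{e:cone} follows by
induction. In particular $\|Q_{a,b}C_{[a,b]}\|^2\le\theta^{t-1}$.

The second property is that
$$Q_{a,b}C_{[a,b]}=Q_{a,b}C_{[a,b]}\Pi_J,\qquad J=[a+t,b-1-t].$$
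Indeed, conjugation by one layer enlarges an interval by at most one site on
each side. So every realization of the cone conjugates $G_J$ into
$G_{[a,b-1]}$, whose elements are absorbed by $Q_{a,b}$. The same applies to
the last factor of $Q$, with $J=[a_{r+1}+t,L-t]$. We obtain disjoint, possibly
empty intervals $J_1,\dots,J_{r+1}$ such that
$$\|QP\psi\|^2\le\theta^{(t-1)r}\,\|\Pi_{J_1}\cdots\Pi_{J_{r+1}}\psi\|^2.$$
The number $u$ of sites outside these intervals is at most $\min(L,5t(r+1))$.

The last squared norm equals $\E|gV\cap g'V|$. Here $g$ and $g'$ are
independent copies of the first $s$ layers followed by a uniform element of
$\prod_iG_{J_i}$. Deleting one gate does not change $g$ on a subgroup of index
at most $|A|$, so it changes $|gV\cap g'V|$ by a factor of at most $|A|$. We
delete from $g$ and $g'$ the gates that cross an end of some $J_i$. There are
at most $4s(r+1)$ of them. The expectation then factors over the intervals
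$J_i$ and the at most $r+2$ complementary intervals. Each $J_i$ contributes a
bounded factor by \eqref{e:limit}, and \eqref{e:hyp} applies to the others.
Thus
$$\|QP\psi\|^2\le\theta^{(t-1)r}D_1^{r+1}e^{\alpha u},$$
where $D_1$ does not depend on $t$ or $L$.

Finally $\alpha u\le\alpha'L+5\eta t(r+1)$. Summing over $Q$ gives
$$\|P\psi\|^2\le e^{\alpha'L}\sum_r\binom Lr\theta^{(t-1)r}
\bigl(D_1e^{5\eta t}\bigr)^{r+1}.$$
This implies \eqref{e:step} with $D'=D_1/\theta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:rect} and \ref{th:tree}]
The adjoint of a circuit is a circuit. We apply Proposition~\ref{p:scales} to
the first and last $O(\log L)$ layers in \eqref{e:moment}, and
Lemma~\ref{l:gap} to the layers in between. The result is that
$$\bigl|\E|gV\cap V'|-\langle v',\Pi v\rangle\bigr|
\le CL\,\theta^{T/2-C\log L}\longrightarrow0.$$
In the tree model each subgroup $B$ occurs in $|A|/|B|$ of the sets $Y$. So by
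\eqref{e:limit},
\begin{align*}
\E|\Hom(\coker M,A)|&\longrightarrow\sum_{B\le A}1,\\
|A|\cdot\E|\Hom(J,A)|&\longrightarrow|A|\sum_{B\le A}|{\wedge^2B}|.
\end{align*}
Every homomorphism is a surjection onto a subgroup. By induction on $|A|$, the
expected numbers of surjections onto $A$ converge to $1$ and $|{\wedge^2A}|$.
The moment theorem in Section~\ref{s:groups} completes the proof.
\end{proof}

The constants in this section depend on $m$, so unlike Theorem~\ref{th:main},
the argument does not reach large primes. We have also not treated
non-bipartite graphs, whose Kasteleyn matrices are alternating.

\begin{question}
For a square grid with weights of law $\mu$, is the limiting probability that
the good part of the cokernel, or of the tree group, is cyclic equal to the
product of the local probabilities?
\end{question}

\section{Appendix: Orbits}
\label{s:orbits}

\begin{proof}[Proof of Lemma~\ref{l:orbits}]
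Let $I=[1,\ell]$ and $R=\Z/m$. In the dimer model, $G_I$ contains the
elementary matrices for consecutive coordinates in the order
$x_1,y_1,x_2,\dots$. Hence it contains all elementary matrices. It preserves
the subgroup $B$ generated by the coordinates. Given two configurations that
generate $B$, each has a generating set of at most $\log_2|A|$ coordinates. If
$\ell$ is large, we can choose a third set of $\lfloor\log_2|A|\rfloor$
positions disjoint from both. In each configuration we can write a fixed list
of generators of $B$ in these positions and then clear all others. So the two
configurations are in the same orbit.

In the tree model $m$ is odd. Give $R^{2\ell}$ the standard symplectic form
$\omega$. Let $e_{2j-1}$ be the basis vector for $x_j$, and let $e_{2j}$ be the
difference of the basis vectors for $y_j$ and $y_{j+1}$. The gates are the
symplectic transvections along $e_1,\dots,e_{2\ell-1}$. These vectors form a
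chain: consecutive ones pair to $\pm1$ and the others are orthogonal. All gates
fix the vector $z=e_1+e_3+\dots+e_{2\ell-1}$.

We claim that $G_I$ is the whole stabilizer of $z$ in $\Sp_{2\ell}(R)$. Let
$\Lambda$ be the span of $e_1,\dots,e_{2\ell-2}$. The stabilizer is
$N\rtimes\Sp(\Lambda)$, where the Heisenberg group $N$ is a central extension
of $\Lambda$ by $R$ with commutator $2\omega$. A'Campo \cite{ACampo} proved
that the transvections along a basis of $\Z^{2g}$ that forms a chain generate a
group containing the level 2 congruence subgroup of $\Sp_{2g}(\Z)$. Since $m$
is odd, $G_I$ contains $\Sp(\Lambda)$. The vector $e=z-e_{2\ell-1}$ is a
unimodular element of $\Lambda$. The quotient of the transvections along
$e_{2\ell-1}$ and $e$ lies in $N$ and maps to $\pm e$. Its conjugates under
$\Sp(\Lambda)$ map to a generating set of $\Lambda$, and their commutators
generate the center of $N$. This proves the claim.

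For $Y=(a+B)\times B$, let $\tilde B\subseteq A\oplus R$ be generated by
$(a,1)$ and $B\oplus0$. Define
$$\Omega_Y=\wedge^2\tilde B,\qquad q(x,y)=(x,1)\wedge(y,0).$$
Since $\tilde B\cong B\oplus R$, the group $\Omega_Y$ has order
$|B|\,|{\wedge^2B}|$ and is generated by the image of $q$. We lift a
configuration by replacing $x_j$ with $(x_j,1)$ and $y_j$ with $(y_j,0)$. It
has span $Y$ if and only if its lift generates $\tilde B$. The second
components of the lift form the vector $z$. So two configurations are in the
same $G_I$-orbit if and only if their lifts are in the same
$\Sp_{2\ell}(R)$-orbit.

It remains to quote the classification of abelian covers of surfaces
\cite{Edmonds,Zimmermann}; see also \cite[\S6]{DT}. For a finite abelian group
$\tilde B$ and large $\ell$, it says that two generating tuples
$(\tilde x_j,\tilde y_j)_{j\le\ell}$ are equivalent under $\Sp_{2\ell}(\Z)$ if
and only if they have the same sum $\sum_j\tilde x_j\wedge\tilde y_j$ in
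$\wedge^2\tilde B=H_2(\tilde B,\Z)$. This sum is the charge.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACampo} N. A'Campo, \emph{Tresses, monodromie et le groupe
symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem{AAV} A. Anshu, I. Arad, and T. Vidick, \emph{Simple proof of the
detectability lemma and spectral gap amplification}, Phys. Rev. B \textbf{93}
(2016), 205142.

\bibitem{BHH} F. Brand\~ao, A. Harrow, and M. Horodecki, \emph{Local random
quantum circuits are approximate polynomial-designs}, Comm. Math. Phys.
\textbf{346} (2016), 397--434.

\bibitem{CDG} F. Chung, P. Diaconis, and R. Graham, \emph{Random walks arising
in random number generation}, Ann. Probab. \textbf{15} (1987), 1148--1165.

\bibitem{CKLPW} J. Clancy, N. Kaplan, T. Leake, S. Payne, and M. M. Wood,
\emph{On a Cohen-Lenstra heuristic for Jacobians of random graphs}, J.
Algebraic Combin. \textbf{42} (2015), 701--723.

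\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups
of number fields}, Lecture Notes in Math. \textbf{1068}, Springer, 1984,
33--62.

\bibitem{DHB} A. Dalzell, N. Hunter-Jones, and F. Brand\~ao, \emph{Random
quantum circuits anti-concentrate in log depth}, arXiv:2011.12277.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, \emph{Nash inequalities for
finite Markov chains}, J. Theoret. Probab. \textbf{9} (1996), 459--510.

\bibitem{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random
3-manifolds}, Invent. Math. \textbf{166} (2006), 457--521.

\bibitem{Edmonds} A. Edmonds, \emph{Surface symmetry I}, Michigan Math. J.
\textbf{29} (1982), 171--183.

\bibitem{FNW} M. Fannes, B. Nachtergaele, and R. Werner, \emph{Finitely
correlated states on quantum spin chains}, Comm. Math. Phys. \textbf{144}
(1992), 443--490.

\bibitem{FW} E. Friedman and L. Washington, \emph{On the distribution of
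divisor class groups of curves over a finite field}, Th\'eorie des nombres
(Qu\'ebec, 1987), de Gruyter, 1989, 227--239.

\bibitem{KLY} D. Y. Kang, J. Lee, and M. Yu, \emph{Random $p$-adic matrices
with fixed zero entries and the Cohen-Lenstra distribution}, arXiv:2409.01226.

\bibitem{Kuperberg} G. Kuperberg, \emph{Kasteleyn cokernels}, Electron. J.
Combin. \textbf{9} (2002), R29, arXiv:math/0108150.

\bibitem{Maples} K. Maples, \emph{Cokernels of random matrices satisfy the
Cohen-Lenstra heuristics}, arXiv:1301.1239.

\bibitem{Meszaros:regular} A. M\'esz\'aros, \emph{The distribution of sandpile
groups of random regular graphs}, Trans. Amer. Math. Soc. \textbf{373} (2020),
6529--6594.

\bibitem{Meszaros:band} A. M\'esz\'aros, \emph{A phase transition for the
cokernels of random band matrices over the $p$-adic integers},
arXiv:2408.13037.

\bibitem{NW} H. Nguyen and M. M. Wood, \emph{Random integral matrices:
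universality of surjectivity and the cokernel}, Invent. Math. \textbf{228}
(2022), 1--76.

\bibitem{Odlyzko} A. Odlyzko, \emph{On subspaces spanned by random selections
of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

\bibitem{Rajagopal} I. Rajagopal, \emph{Universality for cokernels of partially
random integral matrices}, arXiv:2607.06952.

\bibitem{Wood:sandpile} M. M. Wood, \emph{The distribution of sandpile groups
of random graphs}, J. Amer. Math. Soc. \textbf{30} (2017), 915--958.

\bibitem{Wood:integral} M. M. Wood, \emph{Random integral matrices and the
Cohen-Lenstra heuristics}, Amer. J. Math. \textbf{141} (2019), 383--398,
arXiv:1504.04391.

\bibitem{Zimmermann} B. Zimmermann, \emph{Finite abelian group actions on
surfaces}, Yokohama Math. J. \textbf{38} (1990), 13--21.

\end{thebibliography}
\end{document}
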